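\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\T{\mathbb T}
\def\Rr{\mathbb R}
\def\p{\partial}
\def\g{\gamma}
\def\ld{\lambda}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\les{\lesssim}
\def\lea{\lessapprox}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
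\def\cV{\mathcal V}
\def\cW{\mathcal W}

\title[SQG sharp fronts in subcritical spaces]{Existence and continuation of SQG sharp fronts in all subcritical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The scaling of the surface quasigeostrophic (SQG) equation preserves the $\dot H^{3/2}$ norm of a sharp front. We prove local existence of SQG patches with $H^s$ boundary for every $s>\frac32$, for data of any size. The lifespan of a smooth patch is bounded below in terms of this norm and the arc chord constant alone. In particular, curvature in $L^p$ for some $p>1$ is enough to start the evolution, and to continue it.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the surface quasigeostrophic (SQG) equation
\begin{equation}\label{SQG}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-\frac12}\theta\qquad\text{in }\Rr^2 .
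\end{equation}
It describes the boundary temperature of a rotating stratified fluid, and it is a two-dimensional analogue of the 3D Euler equations \cite{CMT}. A \emph{patch}, or \emph{sharp front}, is a weak solution of the form
\begin{equation}\label{patch}
\theta(\cdot,t)=\theta^0\mathbf 1_{\Omega(t)},\qquad \theta^0\in\Rr\setminus\{0\}.
\end{equation}
Every $L^2$ datum has a global weak solution \cite{Resnick}, but this does not tell us whether a patch remains a patch. That question is studied through the motion of $\p\Omega(t)$.

Rodrigo \cite{Rodrigo} constructed smooth periodic fronts and Gancedo \cite{G} constructed patches in $H^k$, $k\ge3$. Their uniqueness is due to C\'ordoba, C\'ordoba and Gancedo \cite{CCG}. Gancedo, Nguyen and Patel \cite{GNP} were the first to allow unbounded curvature, by proving well-posedness in $H^s$ for $s>2$. Ai and Avadanei \cite{AA} obtained the same range for graphs, and Chen and Sun \cite{CS} recently reached $H^2$. In all these works the curvature is square integrable. The symmetry $\theta(x,t)\mapsto\theta(\ld x,\ld t)$ points to a threshold half a derivative lower, since it preserves the $\dot H^{3/2}$ norm of the front. The exponent $\frac32$ is also the one at which an $H^s$ curve ceases to have a continuous tangent. For existence and for persistence of regularity, we close this gap.

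\begin{theo}\label{theo:intro}
Let $s\in(\frac32,3]$, and let $\Omega(0)$ be a bounded domain whose boundary is a simple closed $H^s$ curve. There exist $T>0$ and a solution of \eqref{SQG}--\eqref{patch} on $[0,T]$ whose boundary remains a simple closed $H^s$ curve. The time $T$ depends only on $s$, $\theta^0$, and the $H^s$ norm and arc chord constant of $\p\Omega(0)$. If $\p\Omega(0)$ is smooth, the boundary is smooth on all of $[0,T]$.
\end{theo}

The theorem covers curvature in $L^p$ for any $p>1$, and points at which the front is the graph of $|x|^{1+a}$ for any $a>0$. It also restricts the singularities suggested by the computations in \cite{CFMR,SD}. By \cite{GP}, a regular front that does not approach itself can be continued while its $W^{2,p}$ norm is bounded for some $p>2$. Corollary \ref{coro} lowers this to $p>1$, where $p=1$ is the scale invariant exponent.

\subsection{Contour dynamics equation}
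We identify $\Rr^2$ with $\mathbb C$ and parametrize the boundary counterclockwise by $z(\g,t)$, $\g\in\T=\Rr/2\pi\mathbb Z$, with $|\p_\g z|=\ell(t)$. After rescaling time, and reflecting the plane if necessary, the equation of the front is (see \cite{G})
\begin{equation}\label{CDE}
\p_tz=\cV(z)-\frac V\ell\p_\g z,\qquad
\cV(z)=\int_{-\pi}^{\pi}\Big(\frac{\p_\g z(\g+h)}{|z(\g+h)-z(\g)|}-\frac{\p_\g z(\g)}{\ell|h|}\Big)dh .
\end{equation}
Here $V$ is the real function of mean zero which keeps $|\p_\g z|$ independent of $\g$. It is given in \eqref{angle}. The arc chord constant is $F(z)=\sup_{\g,\,0<|h|\le\pi}|h|/|z(\g+h)-z(\g)|$. The precise form of Theorem \ref{theo:intro} is the following.

\begin{theo}\label{theo:main}
Let $s\in(\frac32,3]$, and let $z_0\in H^s(\T)$ have constant speed and $F(z_0)<\infty$. There is $T>0$, depending only on $s$ and on upper bounds for $\|z_0\|_{\dot H^s}$ and $F(z_0)$, such that \eqref{CDE} has a solution
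\[
z\in C([0,T];H^s(\T))\cap C^1([0,T];C(\T)),\qquad z(0)=z_0,\qquad \sup_{[0,T]}F(z(t))<\infty .
\]
The enclosed domains give a weak solution of \eqref{SQG}. If $z_0\in H^r$ with $s\le r\le3$, then $z\in C([0,T];H^r)$. If $z_0$ is smooth, so is $z$.
\end{theo}

\begin{coro}\label{coro}
If a smooth solution of \eqref{CDE} has finite maximal time of existence $T^*$, then for all $s>\frac32$ and $p>1$,
\[
\lim_{t\to T^*}\big(\|z(t)\|_{\dot H^s}+F(z(t))\big)=\lim_{t\to T^*}\big(\|\p_\g^2z(t)\|_{L^p}+F(z(t))\big)=\infty .
\]
\end{coro}

\subsection{On the proof}
We first describe the difficulty heuristically. Short waves on a front have the dispersion relation $2\xi\log|\xi|$. If we rescale the part of the tangent angle at frequency $\ld$ to unit frequency, we get a wave of mass $m\approx\ld^{3-2s}$ which must be followed for a time $\ld$. As $s\to\frac32$, this is an arbitrarily large power of $1/m$. The wave obeys a cubic equation of focusing type, whose solitons form in time $m^{-2}$. For $s<\frac74$ there is enough time for this, so one should not expect linear dispersive bounds. What has to be shown is that solitons, and bound states of solitons, do not drift to higher frequencies.

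We use frequency envelopes \cite{Tao} and bilinear $L^2$ bounds, and we prove the latter by interaction Morawetz identities \cite{PV}. This scheme is due to Ifrim and Tataru \cite{IT1,IT3}. In the focusing case it reaches times equal to a fixed power of $1/m$ \cite{IT2}. We go further by letting the Fourier weights depend on the solution. We spread the spectral measure until its density is at most a threshold $\eta$. This operation is partial balayage \cite{GS}, and on the line it amounts to taking a convex envelope. Solitons lie in the intervals where the threshold is attained, and our weights are affine on those intervals. The interactions inside such an interval then cancel exactly, by conservation of wave action and momentum. The other interactions, and the motion of the weights, are paid for by an interaction functional in the spirit of Glimm \cite{Glimm}. The resulting inequality bounds the interactions at one threshold by a negative power of $\ld$ times those at a larger threshold, and finitely many iterations suffice. This is done in Section \ref{sec:balanced}.

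The argument requires a Hamiltonian equation with constant coefficients and without bound harmonics. We derive one in each frequency band in Section \ref{sec:remote}. The tangent angle formulation \cite{HLS}, used for patches in \cite{KL}, reduces the main effect of the other frequencies to transport. We then view the band as the angle of an auxiliary graph and apply a Birkhoff normal form. Section \ref{sec:closing} closes the estimates and Section \ref{sec:proof} constructs the solutions.

\begin{rema}
For $s\ge2$ the solution is unique by \cite{CS}. We do not prove uniqueness for $s<2$, and we do not treat $s=\frac32$. For the cubic Schr\"odinger equation, existence through a priori bounds alone goes back to \cite{CCT,KT}.
\end{rema}

\section{A priori estimates for remote interactions}\label{sec:remote}
In Sections \ref{sec:remote}--\ref{sec:closing}, $z$ is a smooth solution of \eqref{CDE}. We write $\Delta_hg=g(\cdot+h)-g$ and $D=-i\p$. We denote the mean of $g$ by $\langle g\rangle$, and the mean zero primitive of $g-\langle g\rangle$ by $\p^{-1}g$. On a circle, with $|h|$ the distance to the origin, we set
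\[
k_a(h)=\frac a{1+a|h|},\qquad \phi_a(h)=\frac a{(1+a|h|)^2}.
\]

\subsection{Preliminaries}
Write $\p_\g z=\ell e^{i\Theta}$ with $\Theta=\g+\vt$, and let
\[
E=\int_0^1e^{i\Delta_{rh}\Theta}dr=\frac{\Delta_hz}{h\,\p_\g z},\qquad G=e^{i\Delta_h\Theta}\frac{\re E}{|E|^3},
\]
\[
\cQ(\Theta)=\int_{-\pi}^\pi(\re G-1)\frac{dh}{h|h|},\qquad
\cC(\Theta)=\int_{-\pi}^\pi(\im G-\Delta_h\Theta)\frac{dh}{h|h|},\qquad
\cL=\p_\g\int_{-\pi}^\pi\Delta_h\frac{dh}{|h|}.
\]
Remove a small interval around $h=0$ in $\cV$, differentiate, and let the interval shrink. This gives
\begin{equation}\label{dV}
\frac{\ell\,\p_\g\cV(z)}{\p_\g z}=\int_{-\pi}^\pi(G-1-ih\Theta_\g)\frac{dh}{h|h|}-2i\Theta_\g=\cQ+i(\cC+\cL\vt-2),
\end{equation}
where the last step is an integration by parts in $h$. In the time variable $d\tau=dt/\ell$, equation \eqref{CDE} becomes
\begin{equation}\label{angle}
\vt_\tau+V\Theta_\g=\cL\vt+\cC(\Theta)-2,\qquad V=\p^{-1}\cQ(\Theta),\qquad \ell_\tau=\langle\cQ(\Theta)\rangle\ell .
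\end{equation}
Up to a bounded multiplier, $\cL=-i\omega(D)$ with $\omega(\xi)=2\xi\log|\xi|+\mathrm{const}\cdot\xi$. The integrand of $\cQ$ is even and at least quadratic in the differences of $\Theta$. That of $\cC$ is odd and at least cubic.

Fix $\delta\in(0,\frac1{10}]$ and $M\geq 1$ such that $\|\vt_0\|_{\dot H^{1/2+\delta}}\le M$ and $|E|\ge1/M$ at $\tau=0$. Let $P_\nu$, $\nu=1,2,4,\dots$, be Littlewood--Paley projections on the nonzero frequencies. For $\ld\ge1$ define
\[
m_\ld=\ld^{-5}+\sup_\nu\ \min\{(\nu/\ld)^5,(\nu/\ld)^\delta\}\,\nu\|P_\nu\vt_0\|_{L^2}^2 .
\]
Then $2^{-5}m_\ld\le m_{2\ld}\le2^{-\delta}m_\ld$, and
\begin{equation}\label{env}
\sum_{\ld\text{ dyadic}}\ld^{a}m_\ld\les1+\|\vt_0\|^2_{\dot H^{(1+a)/2}}\quad(\delta<a<5),\qquad\text{so that}\quad m_\ld\les\ld^{-2\delta}.
\end{equation}
Our first bootstrap assumption on $[0,T]$, $T\le1$, is
\begin{equation}\label{B1}
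\|P_\ld\vt(\tau)\|_{L^2}^2\le A\,\frac{m_\ld}\ld\quad\text{for all dyadic }\ld,\qquad |E|\ge\frac1{2M},
\end{equation}
with $A$ a large absolute constant. It implies, for some $p>1$,
\begin{equation}\label{rough}
\|\vt\|_{\dot H^{1/2+\delta}}+\|\cQ\|_{L^p}+\|\cC\|_{L^p}+\|V\|_{L^\infty}+\|\vt_\tau\|_{H^{-1/2}}\le C(M,\delta).
\end{equation}
Indeed $\|\Delta_h\Theta\|_{L^{2p}}^2\les|h|^{1/p+2\delta}$, and for $p>1$ we have $L^p\subset H^{-1/2}$ and $W^{1,p}\cdot H^{-1/2}\subset H^{-1/2}$.

The second assumption is bilinear. A wave packet carries its odd harmonics along with it, so such pairs of frequencies have to be excluded. Put
\[
\eps=\delta^2/10,\qquad N=\lceil100/\delta\rceil,\qquad n_0=3N.
\]
Let $c>0$ be small. A \emph{window} is an interval $I=\xi_I[1-c,1+c]$ with $\xi_I=\pm(1+c)^j$, $j\ge0$. A smooth partition of unity gives $\vt=\langle\vt\rangle+\sum_I\vt_I$. Two windows are \emph{$n$-consonant} if, in one of the two orders, $|\xi_I/\xi_J-a/b|\le nc$ for some odd integers $a,b$ of modulus at most $n$. They are \emph{dissonant} if they are not $n_0$-consonant. We assume that for dissonant windows with $\mu=|\xi_I|\le\nu=|\xi_J|$,
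\begin{equation}\label{B2}
B(I,J):=\int_0^T\!\!\iint k_\mu(\g-\g')|\vt_I(\g)|^2|\vt_J(\g')|^2\,d\g\,d\g'd\tau\le\mu^\eps\,\frac{m_\mu m_\nu}{\mu\nu}.
\end{equation}
By \eqref{B1}, the same bound always holds with $CT\mu$ in place of $\mu^\eps$. Since $\vt_I$ is band limited, \eqref{B2} gives
\begin{equation}\label{shift}
\|\vt_I(\cdot+h)\vt_J\|_{L^2_{\tau,\g}}^2\les(1+\mu|h|)\,\kappa_\mu\frac{m_\mu m_\nu}{\mu\nu},\qquad\kappa_\mu=\min\{\mu^\eps,T\mu\}.
\end{equation}

A sum of an odd number of fractions with odd numerators and denominators is again such a fraction, and in particular is not zero. Hence for each $n$ there is $n'\ge n$, independent of $c$, with the following property for small $c$.
\begin{equation}\label{odd}
\parbox{0.86\textwidth}{If an odd number (at most $4N$) of windows are joined to $J$ by chains of at most $4N$ $n$-consonances, then the sum of their centers is comparable to $|\xi_J|$ in modulus, and every window within $O(c)|\xi_J|$ of this sum is $n'$-consonant with $J$.}
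\end{equation}
Let $n_1=n_0'$. An \emph{odd sum} of a family of windows is the modulus of the sum of the centers of an odd number of its members.

\begin{lemm}\label{lemm:pairs}
There is $\Lambda=\Lambda(N)$ with the following property. Consider an even number, between $4$ and $4N$, of windows. Let $\nu$ be the largest $|\xi_I|$ and assume $|\sum\xi_I|\le8Nc\nu$. Then either all odd sums are within a factor $\Lambda$ of each other, or the family contains two disjoint pairs that are not $n_1$-consonant, each with a member of size $\gtrsim\nu$.
\end{lemm}
\begin{proof}
Join the $n_1$-consonant members by edges. The two largest members have size $\gtrsim\nu$. If both are isolated, pair them with any two others. Otherwise one of them lies in a component with at least two members, all of size $\gtrsim\nu$. If at least two members lie outside this component, we again have the two pairs. If at most one does, it is close to minus the sum of the others, and \eqref{odd} gives the first alternative.
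\end{proof}
We enlarge $\Lambda$ so that the first alternative also holds for every family of at most $4N$ windows with no dissonant pair.

The constants are chosen in this order: those depending only on $\delta$ and $M$, a band width $R$, then $c$, a length $d_0$, a large frequency $\ld_0$, and finally $T$. Implicit constants may depend on all but the last two. We fix a dyadic $\ld\ge\ld_0$ and put $m=m_\ld$. We write $X\lea Y$ for $X\les(\log\ld)^CY$. The symbol $o(1)$ denotes a quantity which tends to zero as $(T,1/\ld)\to0$.

\subsection{Polynomials and remainders}
Let $P$ be a smooth even multiplier, equal to $1$ for $\ld/R\le|\xi|\le R\ld$ and supported where $\ld/2R\le|\xi|\le2R\ld$. Put $\psi=P\vt$, so that $\|\psi\|_{L^\infty}^2+\ld\|\psi\|_{L^2}^2\les m$. Let $S$ be a smooth projection on $|\xi|\le c^2\ld$. A function is \emph{slow} if its spectrum lies in $|\xi|\le C(N)c^2\ld$.

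A multilinear operator has \emph{class $j$} if it has the form
\[
(g_1,\dots,g_n)\mapsto\int\prod_ig_i(\cdot+h_i/\ld)\,d\varpi(h),\qquad\int(1+|h|)^j|d\varpi|\lea1 .
\]
When $n\le2$ we require this bound without logarithms. A \emph{polynomial} is a sum of boundedly many monomials. In a monomial, an operator of class $1$ acts on pieces $\vt_I$ with $\ld/4R\le|\xi_I|\le4R\ld$, called \emph{factors}, and possibly on slow coefficients of size $\lea m$ in $L^\infty$. Parity always refers to the number of factors. Each argument is $\lea\ld^{-\delta}$. We may therefore stop every Taylor expansion at $N$ arguments, with an error $O(\ld^{-20})$. Since $m\ge\ld^{-5}$, such errors are harmless and we omit them.

To expand $\cQ(\Theta)$ and $\cC(\Theta)$, modify $\re E/|E|^3$ for $|E|<1/2M$ so that it is smooth and still invariant under conjugation. Let $\Theta^{lo}$ be the sum of $\g$ and the part of $\vt$ at frequencies below $\ld^{1/2}$. The difference $\Theta-\Theta^{lo}$ is bounded in $C^\delta$ and is $O(\ld^{-\delta/2})$ in $L^\infty$. Expanding in it to order $N$ gives integrals
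\begin{equation}\label{Gamma}
\Gamma=\int_{-\pi}^\pi\int_{[0,1]^n}b(\g,h,r)\prod_{i=1}^n\Delta_{r_ih}\vt_{I_i}\,d\varpi_n(r)\frac{dh}{h|h|},
\end{equation}
with finite measures $\varpi_n$. We suppress smooth cutoffs acting on the $\vt_{I_i}$. The coefficient is a smooth function of the differences of $\Theta^{lo}$, of definite parity. We split off its value at zero. Thus $b$ is either independent of $\g$ and $h$, or is bounded by an average in $r$ of $|\Delta_{rh}\Theta^{lo}|$ or of $|\Delta_{rh}\Theta^{lo}|^2$, according to its parity. In the latter case $b$ is slow up to $O(\ld^{-\infty})$. We split these one or two differences into windows and count them among the factors. The function $\g$ counts as a factor of frequency $1$ and size $1$, for which \eqref{shift} is trivial. With this convention the terms of $\cQ$ have an even number of factors, at least two. Those of $\cC$ have an odd number, at least three.

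A \emph{term} is one of the following:
\begin{itemize}
\item $\ld$ times a monomial with at least two factors;
\item a monomial, possibly without factors, with one additional argument of the form $\Gamma$ or $P\big(\Theta_\g\,\p^{-1}(1-S)\Gamma\big)$.
\end{itemize}
In the last expression $\Theta_\g=1+\sum\p_\g\vt_I$ contributes one factor, which we call \emph{transported}. A term is \emph{irregular} if some odd sum of its factors lies outside $[2\ld/R,R\ld/2]$.

An \emph{odd remainder} is a sum of irregular terms with an odd number, at least three, of factors, plus a function which is $o(1)(m/\ld)^{1/2}$ in $L^1_\tau L^2$. An \emph{even remainder} is a sum of even irregular terms, plus $g_1+g_2$ with $\|g_1\|_{L^1_\tau L^\infty}+\ld\|g_2\|_{L^1_\tau L^1}=o(1)$. The sums are those obtained by splitting boundedly many expressions into windows. The added functions are called \emph{negligible}. Irregularity persists when more factors are attached to a term.

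\subsection{Reduction to a Hamiltonian equation}
Let $c_1=c_1(N)$ be small. A tuple $(\xi_1,\dots,\xi_n)$ with zero sum is \emph{harmonic} if all but one of the $|\xi_i|$ are within a factor $1+c_1$ of each other, and the remaining one is at least twice as large.

\begin{prop}\label{prop:reduction}
There are a real function $w$ with spectrum in the support of $P$, and a real slow function $U$ with $\|U\|_{L^\infty}\le C(M,\delta)$, such that
\begin{equation}\label{weq}
w_\tau+Uw_x+i\omega(D)w=\ld\,\cN+f,\qquad\cN=-i\sgn(D)\nabla H(w).
\end{equation}
Here $f$ is an odd remainder and $U_x$ is an even remainder. The real Hamiltonian $H$ is a sum of integrals of operators of class $2$ and of even degree between $4$ and $N$, applied to $w$. Their symbols are supported where all frequencies lie in the support of $P$, and they vanish on harmonic tuples. Finally,
\begin{equation}\label{wpoly}
w=(|D|/\ld)^{-3/2}P\psi+\text{an odd polynomial whose monomials have at least two arguments}.
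\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: localization.} Define $\cQ(\psi)$ and $\cC(\psi)$ by replacing $\Theta$ with $\psi$. Let $V_0=\p^{-1}\cQ(\psi)$ and $U_0=S(V-V_0)$. Applying $P$ to \eqref{angle} gives
\begin{gather*}
\psi_\tau+(V_0+U_0)\psi_\g=\cL\psi+\cC(\psi)+f_0,\\
f_0=\big\{P\cC(\Theta)-\cC(\psi)\big\}+\big\{\psi_\g(1-S)V_0-P(\Theta_\g(1-S)V)\big\}-[P,SV]\vt_\g .
\end{gather*}
In a term which is not irregular, $b$ does not depend on $\Theta^{lo}$, and $P$ acts as the identity on each factor and on each odd product. Such terms cancel in both braces, and in $\cQ(\Theta)-\cQ(\psi)$. The commutator is a bilinear operator with Schwartz kernel acting on $SV_\g$ and $\vt$, and only frequencies of $\vt$ near the edges of the band contribute. Bounded functions are negligible even remainders, because $T\to0$. Thus $f_0$ is an odd remainder and $\p_\g U_0$ is an even one.

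\emph{Step 2: an auxiliary graph.} Consider the infinite curve $Z$ with $Z_\g=e^{i\psi}$. Let $\varkappa=\langle\cos\psi\rangle=1+O(m/\ld)$, and set
\[
x=\varkappa^{-1}\re Z=\g-\sigma(\g),\qquad\langle\sigma\rangle=0,\qquad y(x)=\tan\psi(\g).
\]
Since $|Z(\g\pm\pi)-Z(\g)|=\pi+O(m/\ld)$, the computation \eqref{dV} gives
\[
\p_\g\cV(Z)=\big(\cQ(\psi)+i\cC(\psi)+i\cL\psi+O(m/\ld)\big)Z_\g .
\]
Hence $Z_\tau=\cV(Z)-(V_0+U_0)Z_\g+X$, where
\[
X_\g/Z_\g=\p_\g U_0-\langle\cQ(\psi)\rangle+if_0+O(m/\ld).
\]
The velocity $\cV(Z)$ moves the graph vertically with speed $\im\cV(Z)-y\re\cV(Z)$, and the tangential velocity does not move it. The velocity $X$ carries the slope horizontally with speed $\re X$ and changes it at the rate $(1+y^2)\im(X_\g/Z_\g)$. With $y_h=\int_0^1y(\cdot+rh)\,dr$ we obtain, up to a negligible function,
\begin{equation}\label{graph}
y_\tau+U_1y_x=\p_x\int_{-\pi}^\pi\frac{\Delta_hy}{|h|\sqrt{1+y_h^2}}\,dh+(1+y^2)f_0,\qquad U_1=\frac{\re X-\varkappa_\tau x}{\varkappa}.
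\end{equation}
Here we replaced a prefactor $\varkappa^{-1}$ by $1$ and moved the limits of integration by $O(m/\ld)$. The resulting errors are $\lea m\,(m/\ld)^{1/2}$ in $L^2$.

By \eqref{rough}, $|\varkappa_\tau|+|\sigma_\tau|\les\|\psi\|_{L^2}\|\psi_\tau\|_{L^2}\les m^{1/2}$. Also $|\cV(Z)|+|V_0|\lea m^{1/2}$. Therefore
\[
U_1=-\sigma_\tau+\varkappa^{-1}\big((V_0+U_0)\cos\psi-\re\cV(Z)\big)=SV+o(1),\qquad\p_xU_1=\p_\g U_0-yf_0+O(1).
\]
The functions on the right are evaluated at $\g=x+\sigma(\g)$. Now $\ld S\sigma$ is slow and $O(m)$, while $\ld(1-S)\sigma$ is an even polynomial. By Taylor expansion in $\sigma$, we may therefore evaluate everything at $x$, at the cost of additional arguments. As functions of $x$, then, $y$ is an odd polynomial, $f_0$ is an odd remainder and $\p_xU_1$ is an even remainder. We put $U=SU_1$. The function $y_x(1-S)U_1$ is an odd remainder.

Expand the integral in \eqref{graph} in powers of $y$. The linear part is $\cL y$. Let $y^0$ be the part of $y$ at frequencies below $\ld/8\Lambda R$. Each of its monomials contains a dissonant pair, so $\|y^0\|^2_{L^2_\tau L^\infty}\lea\ld^{\eps-1}m^3$ by \eqref{shift} and Bernstein's inequality. The terms containing $y^0$ twice are thus negligible. Every other nonlinear term contains $(y-y^0)_h=h^{-1}\Delta_h\p^{-1}(y-y^0)$, and so is $\ld$ times an operator of class $1$. Inserting copies of $P$ on its inputs and output changes it by irregular terms.

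The integral term in \eqref{graph} equals $\p_x^3\nabla\mathcal H(y)$, where
\[
\mathcal H(y)=\frac12\int_\T\int_{-\pi}^\pi|h|\int_0^{y_h}\operatorname{arcsinh}r\,dr\,dh\,dx .
\]
It follows that $w_0=(|D|/\ld)^{-3/2}Py$ solves \eqref{weq}, with $H$ replaced by the terms of degree $4$ to $N$ in $\ld^2\mathcal H((|D|/\ld)^{3/2}Pw_0)$. The kernel in degree $n$ decays like $|\ld h|^{1-n}$, so these terms have class $2$.

\emph{Step 3: normal form.} At a harmonic tuple of even length, with the comparable moduli close to $\xi$, the exceptional modulus is close to $k\xi$ for an odd $k\ge3$. Thus $|\sum\omega(\xi_i)|\approx2k\xi\log k\gtrsim\ld$, and the same holds with $2c_1$ in place of $c_1$. For $n=4,6,\dots$ in turn, we cut off the symbol of degree $n$ smoothly to this larger set and divide it by $\ld^{-1}\sum\omega(\xi_i)$. The result generates a canonical transformation which removes the part that was cut off and changes only higher degrees otherwise. Class $2$ and the frequency supports are preserved by smooth symbols and by Poisson brackets.

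Let $\Phi$ be the composition of these transformations, expanded to order $N$, and put $w=\Phi(w_0)$. Then $\Phi'(w_0)$ maps odd remainders to odd remainders. In the difference $\Phi'(w_0)[U\p_xw_0]-U\p_x\Phi(w_0)$, the velocity appears only through
\[
U(x+h_i/\ld)-U(x)=\frac{h_i}\ld\int_0^1U_x(x+rh_i/\ld)\,dr .
\]
This difference is therefore an operator of class $1$ acting on $U_x$ and $w_0$, hence an odd remainder.
\end{proof}

\subsection{Control of the remainders}
A term is \emph{remote} from a window $J$ if one of its odd sums lies outside $[|\xi_J|/\Lambda,\Lambda|\xi_J|]$. If $2\Lambda\ld/R<|\xi_J|<R\ld/2\Lambda$, every irregular term is remote from $J$.

\begin{lemm}\label{lemm:rem}
Let $J$ be such a window. Let $\chi$ be a fixed smooth function of $\xi/\ld$ supported in $J$, and put $g=\chi(D)w$ and $e=k_\ld*|g|^2$. Then
\begin{gather}
\int_0^T\!\!\int|\chi(D)f|\,e^{1/2}+|U_x|\,e\ dx\,d\tau\lea\frac m\ld,\label{rem1}\\
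\int_0^T\!\!\int|\chi(D)f|\,|g|+|U_x(\cdot+h/\ld)|\,|g|^2\,dx\,d\tau\le o(1)(1+|h|)\frac m\ld .\label{rem2}
\end{gather}
These bounds remain true if odd terms remote from $J$ are added to $f$.
\end{lemm}
\begin{proof}
The negligible parts are handled by H\"older's inequality. Consider a remote term, and count $|g|$ or $e^{1/2}$ as one more factor with window $-J$. For $U_x$ we count it twice, with windows $\pm J$.

Suppose a window $I$ is not $n_1$-consonant with $J$. By \eqref{odd}, each monomial of $g$ has a factor dissonant with $I$. We bound its other arguments in $L^\infty$. Then \eqref{shift} holds for the pair $(\vt_I,g)$, and it holds with a logarithmic loss for $(\vt_I,e^{1/2})$.

Let $\nu_i$ be the frequencies of all the factors and $\nu=\max\nu_i\gtrsim\ld$. The term contributes only if its windows satisfy the hypothesis of Lemma \ref{lemm:pairs}, and remoteness excludes the first alternative. We thus have two pairs, with upper frequencies comparable to $\nu$ and lower frequencies $\nu_a,\nu_b$. We estimate both pairs in $L^2_{\tau,x}$ by \eqref{shift}. Each other factor is bounded in $L^\infty$ by $m_{\nu_i}^{1/2}$, up to a logarithm for $e^{1/2}$.

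It remains to integrate the kernel against the cost of the translations in \eqref{shift}. The outer operator translates by $h_i/\ld$, and its first moment pays for this. Note that if $\nu_a\gg\ld$, both members of that pair lie in the same argument and are translated together. A transported factor of frequency $\nu_i$ comes with a smooth kernel at scale $1/\max\{\nu_i,\ld\}$, of mass $\les\min\{1,\nu_i/\ld\}$. A difference in \eqref{Gamma} is bounded by $\min\{1,\nu_i|h|\}$ times an average of translates of $|\vt_{I_i}|$.

Assign to $a$ and $b$ two distinct differences in \eqref{Gamma}, using $a$ or $b$ itself whenever it is one. For every $\nu_i\le\nu$,
\[
\min\{1,\nu_a|h|\}(1+\nu_a|h|)^{\frac12}\les|\nu_ah|^{\frac12},\qquad
\min\{1,\nu_i|h|\}(1+\nu_a|h|)^{\frac12}\les|\nu h|^{\frac12}.
\]
Both bounds improve by $|\nu h|^{1/2}$ when $\nu|h|\le1$. If $a$ is not a difference, then either $\nu_a\gtrsim\ld$, or $a$ is transported and brings the factor $\nu_a/\ld$. In all cases the kernel contributes at most $(\log\nu)^C(\nu/\ld)(\nu_a\nu_b)^{1/2}$. This is also true for $\ld$ times a monomial. The contribution of the term is therefore at most
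\[
C\ld^{-1}(\log\nu)^C(\kappa_{\nu_a}\kappa_{\nu_b})^{\frac12}\prod_im_{\nu_i}^{1/2}.
\]

The two upper members give $m_\nu\les(\ld/\nu)^\delta m$, and the other factors are summable by \eqref{env}. The terms with a third factor of frequency $\gtrsim\ld^{1/2}$, or with a coefficient of size $\lea m$, add up to $\lea\ld^{-\delta/4}m/\ld$. A transported factor below $\ld^{1/2}$ leaves an unused gain of $\ld^{-1/4}$. In the remaining terms $\nu\approx\ld$, the outer operator has at most two arguments, and $a,b$ are differences of $\Theta^{lo}$. The integral in $h$ is then $\les(\nu_a\nu_b)^{1/2}\log(2\nu_a)$. No power of $\log\ld$ enters \eqref{rem2}, and these terms add up to at most
\[
C(1+|h|)\frac m\ld\Big(\sum_{\mu\text{ dyadic}}(m_\mu\kappa_\mu)^{\frac12}\log2\mu\Big)^2 .
\]
The last sum tends to zero with $T$ by dominated convergence.
\end{proof}

\section{A priori estimates for balanced interactions}\label{sec:balanced}
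We multiply space and time by $\ld$ and call the new variables $x$ and $t$. The circle has length $2\pi\ld$ and $0\le t\le\ld T$. The positive frequency part $v$ of $w$ satisfies
\begin{equation}\label{veq}
v_t+Uv_x+i\omega(D)v=\cN+f,\qquad\|v\|_{L^2}^2\les m,\qquad\omega''(\xi)=2/\xi,
\end{equation}
where $\cN$ and $f$ now denote positive frequency parts. In \eqref{rem1} and \eqref{rem2}, $m/\ld$ becomes $m$. We write $(g,g')=\re\int\bar gg'$ and $\cA g=k_1*g$. For an interval $I$ we denote the center by $\xi_I$ and the concentric dilates by $CI$, and we set
\[
e_I=\cA|\mathbf 1_I(D)v|^2 .
\]
We use parts (i) and (ii) of Lemma \ref{lemm:app} without comment.

\subsection{Preliminaries}
Given $R_0\ge4$, let $j_*=\lceil2/\eps\rceil+3$ and
\[
B_j=\big[(8\Lambda)^{-j}R_0^{-1},(8\Lambda)^jR_0\big],\qquad B_j'=\big[\tfrac12\min B_j,2\max B_j\big],\qquad R=(8\Lambda)^{j_*+3}R_0 .
\]
Below $0\le j\le j_*$. Let $\rho=\rho_t$ be the measure which spreads the squared $L^2$ norm of each Fourier mode of $v$ uniformly over the cell of length $1/\ld$ centered at its frequency. An interval $I$ is \emph{$\eta$-good} at time $t$ if
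\[
\rho([\xi_I-r,\xi_I+r])\le\eta r\qquad\text{for all }r\ge|I| .
\]
Any interval $I'$ with $|I'|\gtrsim|I|$ and $\dist(I,I')\les|I'|$ is then $C\eta$-good.

Let $L=L(N)$ be large. Let $d_0$ be a dyadic number, small in terms of $c$, $R$ and $L$, and let $d_*\approx\ld^{-1/3}$ be dyadic. We only use thresholds
\begin{equation}\label{range}
C_2m\le\eta\le\ld^{-3\delta/2},\qquad\eta'=\ld^\eps\eta,
\end{equation}
where $C_2$ is so large that every interval of length at least $d_0$ is $C_2m$-good. Two dyadic intervals of the same length $d\in[d_*,d_0]$ form an \emph{admissible pair} if their distance is at least $Ld$, and at most $4Ld$ when $d<d_0$. Define
\[
\cD_j(\eta)=\frac{\eta m}\ld+\sum|I|\int e_Ie_J\,dx,\qquad\cK_j(\eta)=\int_0^{\ld T}\cD_j(\eta)\,dt,
\]
where the sum runs over admissible pairs in $B_j$ with $I$ $\eta$-good at time $t$. By Bernstein's inequality,
\begin{equation}\label{trivial}
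\sum_{|I|=d,\ I\ \eta\text{-good}}d\int e_{CI}^2\lea\eta m\,d^3,\qquad\text{hence}\quad\cK_j(\eta)\lea\ld\,\eta m .
\end{equation}
The first term of $\cD_j$ thus accounts for the lengths $d\les d_*$. The aim of this section is the following estimate.

\begin{prop}\label{prop:K}
For $C_2m\le\eta\le\ld^{2\eps}m$ we have $\cK_1(\eta)\lea\eta m$.
\end{prop}

We begin by decomposing the Hamiltonian. Let $C_1=C_1(N)$ be a large power of two, with $L\gg C_1$. A smooth partition of unity in the mean and the standard deviation of the moduli $|\xi_i|$ gives
\[
H=H_\infty+\sum_QH_Q,\qquad\cN=\cN_\infty+\sum_Q\cN_Q .
\]
The intervals $Q$ have dyadic length $q\in[d_*,C_1d_0]$, with bounded overlap for each $q$. In $H_Q$ all the moduli lie in $Q$, and their diameter is at least $q/C(N)$ if $q>d_*$. In $H_\infty$ the same lower bound holds with $q=C_1d_0$. The frequencies add up to zero, so $H_Q$ contains $v$ and $\bar v$ equally often. Its kernel satisfies $\int(1+q|h|)^2|d\varpi|\lea1$. Being invariant under phase rotations and translations, it obeys
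\begin{equation}\label{NQ}
(a(D)v,\cN_Q)=0\quad\text{if $a$ is real and affine on }Q,\qquad\qquad|\cN_Q|\lea e_{2Q}^{3/2}.
\end{equation}

Let $q>d_*$, and split all the arguments of $H_Q$ by a smooth partition $\sum P_{I'}$ into intervals of length $q'=5q/C_1$. Every nonzero piece has two disjoint pairs of intervals at distance at least $10q'$. To see this, join the closer intervals by edges. If there are no two such pairs, one component contains all the intervals except at most one. The zero sum condition then puts the last interval within $C(N)q'$ of the others. This contradicts the lower bound on the diameter when $C_1$ is large. The same argument applies to $H_\infty$, because the only other position for the last interval gives a harmonic tuple.

Let $Z_Q$ be the sum of $\int e_{3I'}e_{3J'}$ over these pairs, and $Z_Q=\int e_{2Q}^2$ if $q=d_*$. We bound the arguments outside the two pairs in $L^\infty$ and use the Cauchy--Schwarz inequality. This gives
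\begin{equation}\label{test}
|(g,\cN_Q)|\lea\varsigma Z_Q\qquad\text{whenever }|P_{I'}g|\le\varsigma\,e_{3I'}^{1/2}\text{ for all }I'.
\end{equation}
Each $3I'\times3J'$ is covered by boundedly many admissible pairs of comparable length, unless \eqref{trivial} applies with $d\les d_*$. Summing over $\eta$-good $Q$ near $B_j'$, we get
\begin{equation}\label{ZQ}
\sum qZ_Q\lea\cD_{j+1}(C\eta).
\end{equation}

Now test $\cN_\infty$ against a function $g$ as in \eqref{test}, with spectrum near $B_j'$. The terms with an input outside $B_{j+1}$, or within a factor two of its endpoints, are remote once they are expanded by \eqref{wpoly}. We move them into $f$. What is left satisfies
\begin{equation}\label{Ninf}
|(g,\cN_\infty)|\lea\varsigma\,\cD_{j+1}(C\eta).
\end{equation}
Finally, for each window $J$ near $B_j'$ take a bump $\chi_J$ supported in $J$ and equal to $1$ on $\frac34J$. By \eqref{rem1},
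\begin{equation}\label{E}
\cE:=\sum_J\int|\chi_J(D)f|\big(\cA|\chi_J(D)v|^2\big)^{\frac12}+|U_x|\,\cA|\chi_J(D)v|^2\,dx\qquad\text{satisfies}\quad\int_0^{\ld T}\cE\,dt\lea m .
\end{equation}

\subsection{An adapted frequency variable}
Fix $\eta$ and $\eta'$ as in \eqref{range}. Let $\Psi_*$ be the convex envelope of
\[
\Psi(\xi)=\frac{\eta'}2\xi^2-\int(\xi-\xi')_+\,d\rho(\xi'),
\]
and define
\[
\cS_t=\{\Psi_*<\Psi\},\qquad\Xi=\Psi_*'/\eta',\qquad Y=\eta'(\xi-\Xi),\qquad\tilde\rho=\p_\xi Y .
\]
Below, a weight $a$ built from these objects acts on $v$ through its averages over the cells. Thus $(a(D)v,v)=\int a\,d\rho$. Averaging preserves affine functions and Lipschitz bounds.

\begin{lemm}\label{lemm:Xi}
The function $\Xi$ is Lipschitz in $(\xi,t)$, with $0\le\p_\xi\Xi\le1$. Moreover:

\textup{(i)} $\Xi$ and, for almost every $t$, $\p_t\Xi$ are constant on each component $\Sigma$ of $\cS_t$. We have $\rho(\Sigma)=\tilde\rho(\Sigma)=\eta'|\Sigma|$, and $\rho=\tilde\rho$ outside $\cS_t$.

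\textup{(ii)} If $\xi\notin\cS_t$, then $\rho([\xi-r,\xi+r])\le4\eta'r$ for all $r>0$.

\textup{(iii)} Suppose one of $\rho,\tilde\rho$ gives mass at most $C\eta r$ to $[\xi-r,\xi+r]$ for all $r\ge d$. Then the components meeting this interval have length $\les\ld^{-\eps}r$, and the other measure obeys the same bound with $2C$.

\textup{(iv)} For almost every $t$ there is a number $Y_0$ such that
\[
\int_{B_j'}|\p_tY-Y_0|\,d\xi\lea\cD_{j+1}(C\eta')+\cE .
\]
\end{lemm}
\begin{proof}
Both $\Psi$ and $\Psi_*$ are $C^{1,1}$. The envelope is affine on each component. Off $\cS_t$ the two functions have the same first derivative, and almost everywhere the same second derivative. This proves the assertions about a fixed time in (i), and the bounds on $\p_\xi\Xi$. If $\xi\notin\cS_t$, then $\Psi(\xi+2r)+\Psi(\xi-2r)\ge2\Psi(\xi)$, which gives (ii). In (iii), a component meeting the interval satisfies $\eta'|\Sigma|\le C\eta(r+|\Sigma|)$. The claim follows from this and (i).

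Let $\Pi_t$ replace a function by its affine interpolant on each component of $\cS_t$. On derivatives, it acts by averaging over the components. This action is symmetric, and it does not increase Lipschitz constants. We have $\Psi_*(t')\le\Pi_t\Psi(t')$ for all $t'$, with equality at $t'=t$. Since $\Psi_*$ is locally Lipschitz in $(\xi,t)$, it follows that $\p_t\Psi_*=\Pi_t\p_t\Psi$ almost everywhere. Hence $\p_tY=-(\Pi_t\p_t\Psi)'$ is bounded and is constant on components.

Let $a_0$ be supported in $B_j'$ with $\Lip a_0\le1$, and let $a=\Pi_ta_0$. The components have length $\les\ld^{-\eps}$, so $a$ is supported near $B_j'$. By symmetry,
\[
-\int a_0'\,\p_tY\,d\xi=\int a\,\p_t\rho=2(a(D)v,v_t).
\]
Insert \eqref{veq}. The dispersive term vanishes. The transport term and $f$ contribute $\lea\cE$, by a partition of unity in frequency and Lemma \ref{lemm:app}(iv). For $\cN_\infty$ we use \eqref{Ninf}. If $3Q\subset\cS_t$, the contribution of $\cN_Q$ vanishes by \eqref{NQ}. Otherwise $Q$ is $C\eta'$-good by (ii). In that case \eqref{NQ} lets us replace $a$ with $a-a(\xi_Q)$, and \eqref{test} applies with $\varsigma\lea q$. Now \eqref{ZQ} and duality give (iv).
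\end{proof}

\subsection{Local conservation laws}
Let $I\subset B_j$ be dyadic of length $d\in[d_*,d_0]$, and put $I^*=10C_1I$. Take bumps $\beta=\beta_I$ and $\chi$ of fixed profiles, with $\mathbf 1_I\le\beta\le\mathbf 1_{2I}$ and $\mathbf 1_{3I}\le\chi\le\mathbf 1_{5I}$. Let $\Xi_I$ be $\Xi$ minus the mean of $\Xi-\xi$ over $I$, and set
\[
a=\beta^2(\Xi_I)+(\beta^2)'(\Xi_I)(\xi-\Xi_I).
\]
This weight is affine on each component of $\cS_t$. Put $b(D)=a(D)-\beta(D)^2$ and
\[
M_I=|\beta(D)v|^2+\re\big(\overline{b(D)v}\,\chi(D)v\big).
\]
Suppose $I$ is $C\eta$-good. By Lemma \ref{lemm:Xi}(iii), $|\xi-\Xi_I|\les\ld^{-\eps}d$ on $5I$. As $\Xi_I$ is monotone, $b$ is supported in $3I$, and
\begin{equation}\label{b}
\Lip b\les\ld^{-\eps}/d,\qquad\big|M_I-|\beta(D)v|^2\big|\lea\ld^{-\eps}e_{I^*},\qquad\|M_I\|_{L^1}\les\rho(I^*)\les\eta d .
\end{equation}

\begin{lemm}\label{lemm:law}
At almost every time at which $I$ is $C\eta$-good, and for every real $W(x)$,
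\begin{multline}\label{law}
\Big|\int W\p_tM_I-\int W'\big(\omega'(\xi_I)+U\big)M_I\Big|\le\big(\|W\|_{L^\infty}+\|W'\|_{L^1}\big)R_I\\
+d\int|W'|\Big(\frac{C_0}{\xi_I}\,\phi_d*|\beta(D)v|^2+C\ld^{-\eps}(\log\ld)^Ce_{I^*}\Big).
\end{multline}
Here $C_0$ is absolute, and the numbers $R_I=R_I(t)\ge0$ satisfy
\begin{equation}\label{RI}
\sum_{I\ C\eta\text{-good}}|I|\,R_I\lea\cD_{j+1}(C\eta')+\cE .
\end{equation}
If $d=d_0$, then also $R_I\le R_I^0+C(\log\ld)^C\big(\cD_{j+1}(C\eta')+\ld^{-\eps}\cE\big)$ with $\int R_I^0\,dt=o(1)m$.
\end{lemm}
\begin{proof}
We omit the argument $D$ from multipliers. We have $\int WM_I=(\cW v,v)$ with the self-adjoint operator $\cW=\beta W\beta+\frac12(bW\chi+\chi Wb)$. The function $\cW v$ has spectrum in $5I$. By Lemma \ref{lemm:app}(iii),
\begin{equation}\label{Wv}
|\cW v|\lea\|W\|_{L^\infty}e_{5I}^{1/2},\qquad|\cW v-Wav|\les\eta^{\frac12}\cA|W'| .
\end{equation}
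We estimate the contributions to $\int W\p_tM_I$ in turn.

\emph{Dispersion.} Under the linear flow, a product $\bar g_1g_2$ of functions with spectrum in $5I$ has a flux with symbol $(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$. This is $\omega'(\xi_I)$ plus a symbol of size $d/\xi_I$ which is smooth at scale $d$. The latter part gives the second line of \eqref{law}.

\emph{The source.} It contributes $2(\cW v,f)$. By \eqref{Wv}, its share of $R_I$ is $\lea\cE$. There are $\les1/d$ intervals of length $d$, so this agrees with \eqref{RI}.

\emph{Transport.} Besides $\int W'UM_I$, we get $\int WU_xM_I$ and terms $(Wb_2v,[U,b_1]v_x)$ with $b_1,b_2\in\{\beta,b,\chi\}$. Split $v_x$ into intervals $I'$ of length $d$. Since $U$ is slow, only those within $O(c^2+d)$ of $I$ occur. For $I'\subset9I$ we use Lemma \ref{lemm:app}(iv). For the other $I'$, only the frequencies of $U$ comparable to $\dist(I,I')$ matter, and that part of $U$ is $\les\cA|U_x|/\dist(I,I')$. The share of $R_I$ is thus
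\[
\lea\sum_{I'}\frac1{d+\dist(I,I')}\int|U_x|(e_{5I}+e_{I'}).
\]
After multiplying by $d$ and summing over $I$, this is $\lea\cE$.

When $d=d_0$, we let $R_I^0$ collect the source and transport terms coming from $|\beta v|^2$. Their kernels are Schwartz functions, so \eqref{rem2} gives $\int R_I^0\,dt=o(1)m$. The terms containing $b$ gain $\ld^{-\eps}$ by \eqref{b}.

\emph{Motion of the weight.} We have $\p_ta=(\beta^2)''(\Xi_I)(\xi-\Xi_I)\p_t\Xi_I$. Let $\varphi^2$ be the density of $\rho$. The $n$th Fourier coefficient of $W$ is $\les(\|W\|_{L^\infty}+\|W'\|_{L^1})/(1+|n|)$. The share of $R_I$ is therefore at most
\[
\frac{C\ld^{-\eps}}d\int_{3I}|\p_t\Xi_I(\xi)|\int\frac{\varphi(\xi)\varphi(\xi')\,d\xi'}{\ld^{-1}+|\xi-\xi'|}\,d\xi .
\]
The inner integral is $\lea\sum_r\rho([\xi-r,\xi+r])/r$, over dyadic $r$ with $1/\ld\le r\les1$. By Lemma \ref{lemm:Xi}(ii) this sum is $\lea\eta'$ outside $\cS_t$. Its mean over a component $\Sigma$ obeys the same bound. For $r\ge|\Sigma|$ we apply (ii) at an endpoint of $\Sigma$, and for $r<|\Sigma|$ we use Fubini's theorem and $\rho(3\Sigma)\les\eta'|\Sigma|$. Since $\p_t\Xi_I$ is constant on $\Sigma$, we arrive at
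\[
\ld^{-\eps}d^{-1}\int_{5I}|\p_tY-Y_0|\,d\xi,
\]
up to logarithms. This is controlled by Lemma \ref{lemm:Xi}(iv).

\emph{Wide interactions.} If $q\ge C_1d$ and $Q$ meets $5I$, then $Q$ is $C\eta$-good. By \eqref{Wv} and \eqref{test}, $|(\cW v,\cN_Q)|\lea\|W\|_{L^\infty}Z_Q$. Each $Q$ meets $\les q/d$ of the intervals $5I$, so \eqref{ZQ} gives \eqref{RI}. For $\cN_\infty$ we use \eqref{Ninf} in the same way.

\emph{Narrow interactions.} Let $q<C_1d$ and let $Q$ meet $5I$, so that $3Q\subset I^*$ and $\|e_{2Q}\|_{L^\infty}\lea q\eta d$. Any function $g$ with $|g|\les(\eta d/q)^{1/2}\cA|W'|$ satisfies, by \eqref{NQ},
\begin{equation}\label{err}
|(g,\cN_Q)|\lea\eta d\int|W'|\,e_{2Q}.
\end{equation}
These bounds add up to $\lea\eta d\int|W'|e_{I^*}$. This fits in the second line of \eqref{law}, because $\eta\le\ld^{-\eps}$.

Let $P_Q$ be a smooth cutoff to $2Q$ which equals $1$ on $Q$, and let $v_Q=P_Qv$. By \eqref{Wv} and Lemma \ref{lemm:app}(iii), we may replace $\cW v$ by $Wav_Q$ at the cost \eqref{err}. If $3Q\subset\cS_t$, let $a_Q$ be the affine function which agrees with $a$ on $2Q$. Otherwise $Q$ is $C\eta'$-good, and we let $a_Q=a(\xi_Q)$. In this second case, commuting $P_{I'}$ with $W$ again costs \eqref{err}, and then \eqref{test} bounds $(W(a-a_Q)v_Q,\cN_Q)$ by $\|W\|_{L^\infty}(q/d)Z_Q$, up to logarithms. This goes into $R_I$, by \eqref{ZQ}.

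We are left with $(Wa_Qv_Q,\cN_Q)$, where $a_Q=\alpha_0+\alpha_1(\xi-\xi_Q)$ with $|\alpha_0|+q|\alpha_1|\les1$. Up to a constant factor, it is the derivative in the direction $iWa_Qv_Q$ of
\[
H_Q=\sum_n\iint\prod_{i=1}^nv_Q(x+h_i)\overline{v_Q(x+h_i')}\,d\varpi_n(h,h')\,dx,\qquad n\ge2 .
\]
Replace each translate of $W$ by $W(x)$. The differentiated product becomes $W\alpha_1\p_x$ of the product, because the phase rotation cancels, and we integrate by parts. The differences of $W$ are integrals of $W'$ over segments of length $|h_i|$ or $|h'_i|$. We bound all but two factors in $L^\infty$ and use the second moment of $\varpi_n$. Both contributions are then $\lea q^{-1}\|e_{2Q}\|_{L^\infty}\int|W'|e_{2Q}$, which is again \eqref{err}.
\end{proof}

\subsection{Control of $\cK_1$}
\begin{proof}[Proof of Proposition \ref{prop:K}]
Let $(I,J)$ be an admissible pair of length $d$ in $B_j$. Put $K_d=\p^{-1}k_d$ and
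\[
\cI=\iint K_d(x-y)M_I(x)M_J(y),\qquad X=\iint k_d(x-y)|\beta_Iv(x)|^2|\beta_Jv(y)|^2 .
\]
Then $\int e_Ie_J\lea X$. Consider a time at which $I$, and hence $J$, is $C\eta$-good. We apply Lemma \ref{lemm:law} to $I$ with $W=K_d*M_J$, and to $J$ with $W=-K_d*M_I$. In both cases $\|W\|_{L^\infty}+\|W'\|_{L^1}\lea\eta d$.

The main term of $\p_t\cI$ is $(\omega'(\xi_I)-\omega'(\xi_J))X$, and $|\omega'(\xi_I)-\omega'(\xi_J)|\ge Ld/\min\{\xi_I,\xi_J\}$. Since $k_d*\phi_d\le Ck_d$ with an absolute constant, it absorbs the terms containing $C_0$ when $L$ is large. For the velocity $U$, we have $|K_d'(x-y)||U(x)-U(y)|\lea\cA|U_x|(x)$. The mean of $k_d$ is $\lea1/\ld$. Using \eqref{b}, we find, for a fixed sign and some $c'>0$,
\begin{equation}\label{mor}
c'dX\pm\p_t\cI\lea\eta d(R_I+R_J)+\eta d\int|U_x|e_{I^*}+\ld^{-\eps}d\int e_{I^*}e_{J^*}+\frac\eta\ld\rho(I^*).
\end{equation}

Goodness depends on time, so we introduce a cutoff. Take a bump $\chi_0$ with $\mathbf 1_{[-1,1]}\le\chi_0\le\mathbf 1_{[-2,2]}$, and let
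\[
\zeta_I(t)=\chi_0\Big(\max_r\frac1{4\eta r}\int\chi_0\Big(\frac{\xi-\xi_I}r\Big)d\tilde\rho\Big),
\]
with the maximum over dyadic $r\in[d,d_0]$. By Lemma \ref{lemm:Xi}(iii), $\zeta_I=1$ if $I$ is $\eta$-good, and $I$ is $C\eta$-good on the support of $\zeta_I$. There $|\cI|\lea\eta d\,\rho(I^*)\les(\eta d)^2$. Integrating by parts in $\xi$ gives
\[
|\p_t\zeta_I|\les\sum_r\frac1{\eta r^2}\int_{|\xi-\xi_I|\le2r}|\p_tY-Y_0|\,d\xi,\qquad\text{so}\qquad\sum_{(I,J)}|\cI\,\p_t\zeta_I|\lea\eta\int_{B_j'}|\p_tY-Y_0|\,d\xi .
\]

Multiply \eqref{mor} by $\zeta_I$, integrate in time and sum over the admissible pairs. The boundary terms are $\lea\eta m$. The intervals $I^*$ and $J^*$ are $C\eta$-good, and they are separated because $L\gg C_1$. By \eqref{E}, \eqref{RI} and Lemma \ref{lemm:Xi}(iv),
\[
\cK_j(\eta)\lea\eta m+\eta\,\cK_{j+1}(C\ld^\eps\eta)+\ld^{-\eps}\cK_{j+1}(C\eta).
\]
In terms of $x_j(\eta)=\cK_j(\eta)/\eta m$, and for $\eta$ in the range \eqref{range}, this gives
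\[
x_j(\eta)\lea1+\ld^{-\delta}x_{j+1}(C\ld^\eps\eta)+\ld^{-\eps}x_{j+1}(C\eta).
\]
Iterate from $j=1$, and stop each branch once its accumulated factor is at most $\ld^{-2}$. A branch has at most $2/\eps+1$ steps, and at most $2/\delta+1$ of them multiply the threshold by $\ld^\eps$. All thresholds are thus $\les\ld^{-2\delta+\eps(3+2/\delta)}$, and \eqref{range} holds throughout. At the end of each branch, \eqref{trivial} gives $x_j\lea\ld$. Hence $x_1(\eta)\lea1$.
\end{proof}

Take $j=0$, $\eta=C_2m$ and $d=d_0$ in Lemma \ref{lemm:law}. Then $I$ is good at all times, and $\cK_1(C\eta')\lea\ld^\eps m^2$. Therefore
\begin{equation}\label{source}
\int_0^{\ld T}R_I\,dt=o(1)\,m .
\end{equation}

\section{Propagation of the bilinear bounds and of the arc chord condition}\label{sec:closing}
\begin{prop}\label{prop:apriori}
There is $T=T(M,\delta)>0$ such that every smooth solution satisfies \eqref{B1} on the part of $[0,T]$ on which it is defined.
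\end{prop}
\begin{proof}
The solution is smooth and $m_\ld\ge\ld^{-5}$. Hence the best constants in \eqref{B1} and \eqref{B2} depend continuously on the length of the time interval, and both assumptions hold on a short one. It suffices to improve them. Once $\ld_0$ is fixed, the frequencies $\les\ld_0$ are handled by taking $T$ small. For \eqref{B1} this follows from \eqref{rough}, and for \eqref{B2} from the bound $CT\mu$.

\emph{The arc chord condition.} Interpolating in \eqref{rough} gives $\|\vt(\tau)-\vt_0\|_{L^\infty}\les\tau^a$ for some $a>0$. Thus $|E|\ge3/4M$ for small $T$.

\emph{The envelope.} Take $R_0=4$, and let $R_1$ be the corresponding $R$. Cover $[\frac12,2]$ by dyadic intervals of length $d_0$. By \eqref{law} with $W=1$ and \eqref{source}, each $\int M_I$ changes by $o(1)m$. Using \eqref{b} and \eqref{wpoly}, and returning to the original variables, we get
\[
\|P_\ld\vt(\tau)\|_{L^2}^2\le C\sum_{\ld/8\le\nu\le8\ld}\|P_\nu\vt_0\|_{L^2}^2+o(1)\frac m\ld\le(C'+o(1))\frac m\ld ,
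\]
with $C$ and $C'$ absolute. We choose $A=4C'$.

\emph{Distant frequencies.} Let $\mu\ge\ld_0$ and $\ld\ge R_2\mu$ be dyadic. We take $R_2$ so large that all windows of the $R_1$-band at $\mu$ are dissonant with all those of the $R_1$-band at $\ld$. Let $M_I^\ld$ and $M_J^\mu$ be densities as in the previous step, written on $\T$ in the time $\tau$. Differentiate $\iint(\p^{-1}k_\mu)(x-y)M_I^\ld(x)M_J^\mu(y)$ by \eqref{law}, and let
\[
X=\int_0^T\!\!\iint k_\mu(x-y)|\beta_Iv^\ld(x)|^2|\beta_Jv^\mu(y)|^2 .
\]
The two group velocities differ by $2\log(\ld/\mu)+O(1)$. The two velocities $U$ and the terms containing $C_0$ contribute at most $C(M,\delta)X$. Here we use that $d_0\,k_\mu*\phi_{d_0\nu}\le Ck_\mu$ for $\nu\ge\mu$, with $C$ absolute. These terms are absorbed if $R_2=R_2(M,\delta)$ is large.

We have $\|k_\mu\|_{L^1}\les\log\mu$. So the boundary terms, the mean of $k_\mu$ and the sources \eqref{source} contribute $\les\log(\ld/\mu)\log\mu\cdot m_\mu m_\ld/\mu\ld$. Each remaining error carries a factor $\nu^{-\eps}(\log\nu)^C$ with $\nu=\mu$ or $\nu=\ld$. We estimate it by \eqref{B2}, after using \eqref{wpoly}. Hence
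\[
X\les\big(\log\mu+o(1)\mu^\eps\big)\frac{m_\mu m_\ld}{\mu\ld}\qquad\text{as }\mu\to\infty .
\]
By \eqref{wpoly}, a piece of $\vt$ at frequency $\ld$ is a smooth multiplier applied to the functions $\beta_Iv^\ld$ or their conjugates, plus monomials with an extra factor $\lea m_\ld$. The same holds at frequency $\mu$. We estimate these monomials by \eqref{B2} again. This gives \eqref{B2} with an additional factor $\frac12$ when $\ld_0$ is large.

\emph{Comparable frequencies.} Let $I,J$ be dissonant windows with centers within a factor $4R_2$ of $\ld$. We apply Section \ref{sec:balanced} again, now with $R_0=16\Lambda R_2$. Neither $R_1$ nor $R_2$ depends on $c$, so $c$ can be taken small enough for both applications.

Solve \eqref{wpoly} for $\vt_I$ by repeated substitution. At each stage, set aside the monomials with a factor whose frequency differs from $|\xi_I|$ by a ratio larger than $2\Lambda$. When expanded in $\vt$, each of these contains a dissonant pair. By \eqref{shift}, its squared $L^2_{\tau,x}$ norm is $\lea\ld^{\eps-2}m^3$. The rest is an odd polynomial in $w$ with slow coefficients, with at most $N$ factors, all having frequency moduli in $\ld B_0$. Do the same for $\vt_J$.

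Consider one monomial in $w$ from $\vt_I$ and one from $\vt_J$, and split their factors into intervals of length $c^2\ld$. Suppose the moduli of all these intervals were within $10c^2\ld$ of one number $\xi$. Then $I$ and $J$ would each contain a point within $C(N)c^2\ld$ of an odd multiple $k\xi$ with $|k|\le N$. This would make them $3N$-consonant. So two of the factors are separated by at least $c^2\ld$. We apply Proposition \ref{prop:K} with $\eta\approx m$ to these two, and bound the other factors in $L^\infty$. In total,
\[
B(I,J)\lea(1+\ld^\eps m)\,m^2/\ld^2 ,
\]
which improves \eqref{B2} when $\ld_0$ is large.
\end{proof}

\section{Proof of the main result--Theorem \ref{theo:main}}\label{sec:proof}
Let $\delta=\min\{s-\frac32,\frac1{10}\}$. The constant $M$, and upper and lower bounds for $\ell(0)$, are controlled by $\|z_0\|_{\dot H^s}$ and $F(z_0)$. By \eqref{angle} and \eqref{rough}, $\ell$ remains comparable to $\ell(0)$ while \eqref{B1} holds. The times $t$ and $\tau$ are therefore comparable.

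Suppose first that $z_0$ is smooth. We use the local theory of \cite{G,CCG}: for $k\ge3$, a constant speed $H^k$ curve with $F<\infty$ has a unique $H^k$ evolution, for a time controlled by its $H^k$ norm and $F$. The parametrization used there differs from ours by a time dependent translation of $\g$. Moser's inequalities give
\[
\|\cQ\|_{L^\infty}\le C,\qquad\|\cQ\|_{H^{k-1}}+\|\cC\|_{H^k}\le C(1+\|\vt\|_{H^k}),
\]
where $C$ depends only on $k$, $\|\Theta_\g\|_{L^\infty}$ and $\inf|E|$. Since $\cL$ is skew-adjoint, the energy estimate for \eqref{angle} is then linear in $\|\vt\|_{H^k}$. Thus the solution stays smooth as long as $\|z\|_{H^3}$ and $F(z)$ are bounded. Proposition \ref{prop:apriori} and \eqref{env} with $a=3$ provide these bounds up to the time $T(M,\delta)$. This proves the theorem for smooth data.

For general $z_0$, mollify $\vt_0$. The differential of the map $\vt\mapsto\int e^{i(\g+\vt)}d\g$ at $\vt_0$ is onto $\mathbb C$, already on some two-dimensional space of smooth real functions. By the implicit function theorem, a correction in this space which tends to zero closes the mollified curve. We obtain smooth closed curves $z_{0,n}\to z_0$ in $H^s$, of constant speed and with $F(z_{0,n})$ bounded. Their envelopes converge to $m_\ld$ for each $\ld$.

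The smooth solutions $z_n$ exist on a common interval and satisfy \eqref{B1} and \eqref{rough}. Along a subsequence, $z_n\to z$ in $C([0,T];H^{3/2+\delta/2})$. On curves with bounded arc chord constant, $\cV$ is continuous from this space to $C(\T)$, and $\cQ$ is continuous to $L^1(\T)$. Hence $z$ solves \eqref{CDE} and $\p_tz$ is continuous. The bounds \eqref{B1} pass to the limit. If $z_0\in H^r$ with $s\le r\le3$, then \eqref{env} with $a=2r-3$ shows that $\sum_\ld P_\ld\vt$ converges in $H^{r-1}$ uniformly in time. Thus $z\in C([0,T];H^r)$.

Finally, $\mathbf 1_{\Omega_n(t)}\to\mathbf 1_{\Omega(t)}$ in $C([0,T];L^2(\Rr^2))$. The Riesz transforms are bounded on $L^2$, so the limit is a weak solution of \eqref{SQG}. This proves Theorems \ref{theo:main} and \ref{theo:intro}.

For Corollary \ref{coro}, suppose that $\|z\|_{\dot H^s}+F(z)$ stays bounded along a sequence $t_n\to T^*$. We may assume $s\le3$. Applying Theorem \ref{theo:main} at time $t_n$ continues the smooth solution beyond $T^*$, which is a contradiction. The second limit follows because $\|z\|_{\dot H^s}\les\|\p_\g^2z\|_{L^p}$ for $1<p\le2$ and $s<\frac52-\frac1p$. \qed

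\appendix
\section{Rough Fourier multipliers}
We work on the circle of length $2\pi\ld$, with $\cA g=k_1*g$. Multipliers are supported in a fixed bounded set. Part (iv) below is an elementary local version of Calder\'on's commutator estimate \cite{Calderon}.

\begin{lemm}\label{lemm:app}
\textup{(i)} For $1/\ld\le d\le d'\le1$ we have $k_d\le k_{d'}$ and $k_d\les k_d*k_{d'}\lea k_d$. Also $(\cA|g|)^2\lea\cA|g|^2$. If $a$ has total variation at most $1$, then $|a(D)g|\les\cA|g|$. In particular $e_{I'}\lea e_I$ for $I'\subset I$.

\textup{(ii)} If $g$ has spectrum in an interval of length $d\in[1/\ld,1]$, then
\[
\|g\|_{L^\infty}^2\les d\|g\|_{L^2}^2,\qquad|g(x+h)|^2\les(1+d|h|)\,(k_d*|g|^2)(x).
\]
If the intervals $Q\subset I$ have equal lengths, at least $1/\ld$, and bounded overlap, then $\sum_Qe_Q\lea e_I$.

\textup{(iii)} $|[a(D),W]g|\les\|a'\|_{L^2}\|g\|_{L^2}\,\cA|W'|$.

\textup{(iv)} $|(g_1,[a(D),U]g_2)|\les\Lip a\int|U_x|\,(\cA|g_1|^2)^{1/2}(\cA|g_2|^2)^{1/2}dx$.
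\end{lemm}
\begin{proof}
Let $\check a$ be the kernel of $a(D)$.

(i) The convolution bounds are direct, and $\|k_1\|_{L^1}\les\log\ld$. Summation by parts gives $|\check a|\les k_1$.

(ii) A smooth reproducing kernel gives $|g|^2\les\phi_d*|g|^2$, and $\phi_d(\cdot+h)\les(1+d|h|)k_d$. For the last claim, split the intervals into boundedly many families with centers at least $d=|Q|$ apart. For each family, the exponentials $e^{i\xi_Qh}$ satisfy Bessel's inequality for the weight $\phi_d$. Hence smooth projections obey $\sum|P_Qg|^2\les\phi_d*|g|^2$. We pass to sharp projections by (i).

(iii) Write $W(x-h)-W(x)$ as an integral of $W'$. The commutator is at most
\[
\int|W'(x-h')|\int_{|h|\ge|h'|}|\check a(h)||g(x-h)|\,dh\,dh' .
\]
By Plancherel's theorem, $\|(1+|h|)\check a\|_{L^2}\les\|a'\|_{L^2}$. The inner integral is thus $\les k_1(h')\|a'\|_{L^2}\|g\|_{L^2}$.

(iv) Split $\check a$ smoothly into a piece on $|h|\les1$ and pieces on $|h|\approx r$, with $r$ dyadic. The symbol of the piece at scale $r$ is $a$ convolved with a bump of mean zero and width $1/r$. Its $L^2$ operator norm is therefore $\les\Lip a/r$, and the first piece obeys this bound with $r=1$. Write $U(y)-U(x)=\int_x^yU_x(x')\,dx'$. For fixed $x'$, the points $x$ and $y$ range over two arcs of length $O(r)$ on opposite sides of $x'$. The integral in $x$ and $y$ is then
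\[
\les\Lip a\cdot r^{-1}\|g_1\|_{L^2(|x-x'|\les r)}\|g_2\|_{L^2(|y-x'|\les r)} .
\]
For $r\approx\ld$ we use $\|U-\langle U\rangle\|_{L^\infty}\le\|U_x\|_{L^1}$ instead. Summing over $r$ by the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} A. Ai and O.-N. Avadanei, Low regularity solutions for the surface quasi-geostrophic front equation, arXiv:2310.20143.
\bibitem{Calderon} A. P. Calder\'on, Commutators of singular integral operators, \emph{Proc. Natl. Acad. Sci. USA} 53 (1965).
\bibitem{CS} S. Chen and Y. Sun, On SQG patches with $H^2$ regularity, arXiv:2611.31923.
\bibitem{CCT} M. Christ, J. Colliander and T. Tao, A priori bounds and weak solutions for the nonlinear Schr\"odinger equation in Sobolev spaces of negative order, \emph{J. Funct. Anal.} 254 (2008).
\bibitem{CMT} P. Constantin, A. J. Majda and E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994).
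\bibitem{CCG} A. C\'ordoba, D. C\'ordoba and F. Gancedo, Uniqueness for SQG patch solutions, \emph{Trans. Amer. Math. Soc. Ser. B} 5 (2018).
\bibitem{CFMR} D. C\'ordoba, M. A. Fontelos, A. M. Mancho and J. L. Rodrigo, Evidence of singularities for a family of contour dynamics equations, \emph{Proc. Natl. Acad. Sci. USA} 102 (2005).
\bibitem{G} F. Gancedo, Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces, \emph{Adv. Math.} 217 (2008).
\bibitem{GNP} F. Gancedo, H. Q. Nguyen and N. Patel, Well-posedness for SQG sharp fronts with unbounded curvature, arXiv:2105.10982.
\bibitem{GP} F. Gancedo and N. Patel, On the local existence and blow-up for generalized SQG patches, \emph{Ann. PDE} 7 (2021).
\bibitem{Glimm} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).
\bibitem{GS} B. Gustafsson and M. Sakai, Properties of some balayage operators, with applications to quadrature domains and moving boundary problems, \emph{Nonlinear Anal.} 22 (1994).
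\bibitem{HLS} T. Y. Hou, J. S. Lowengrub and M. J. Shelley, Removing the stiffness from interfacial flows with surface tension, \emph{J. Comput. Phys.} 114 (1994).
\bibitem{IT1} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, arXiv:2205.12212.
\bibitem{IT2} M. Ifrim and D. Tataru, Long time solutions for 1D cubic dispersive equations, Part II: the focusing case, arXiv:2210.17007.
\bibitem{IT3} M. Ifrim and D. Tataru, Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow, arXiv:2306.00570.
\bibitem{KL} A. Kiselev and X. Luo, The $\alpha$-SQG patch problem is illposed in $C^{2,\beta}$ and $W^{2,p}$, arXiv:2306.04193.
\bibitem{KT} H. Koch and D. Tataru, A priori bounds for the 1D cubic NLS in negative Sobolev spaces, \emph{Int. Math. Res. Not.} (2007).
\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
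\bibitem{Resnick} S. G. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.
\bibitem{Rodrigo} J. L. Rodrigo, On the evolution of sharp fronts for the quasi-geostrophic equation, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem{SD} R. K. Scott and D. G. Dritschel, Numerical simulation of a self-similar cascade of filament instabilities in the surface quasigeostrophic system, \emph{Phys. Rev. Lett.} 112 (2014).
\bibitem{Tao} T. Tao, Global regularity of wave maps II. Small energy in two dimensions, \emph{Comm. Math. Phys.} 224 (2001).
\end{thebibliography}
\end{document}
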